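# Proof of an Effervescent Violation of Cosmic Censorship

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that four dimensional gravity with anti-de Sitter boundary conditions can produce unbounded curvature that is visible from infinity. We construct one smooth, slowly varying boundary metric for which this happens for all initial data near the AdS soliton, within the class of polarised toroidally symmetric vacuum solutions. The solutions are smooth for all time and have no horizon. Neither a Maxwell field nor an ergoregion is needed.

## I. Introduction and Summary

Cosmic censorship [1] asserts that gravity generically hides regions of large curvature, and in four dimensions its status is unsettled. We use the formulation of Horowitz, Santos and Way [2]. A counterexample is an open set of smooth initial data, each of which evolves to unbounded visible curvature, possibly in infinite time. It is not enough to find a different open set for each curvature bound, as in critical collapse.

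Ref. [2] proposed such an example in Einstein-Maxwell theory with anti-de Sitter (AdS) boundary conditions, driven by a boundary electric field. Crisford and Santos [3] evolved an axisymmetric version for a finite time and found growth consistent with a power law. Charged matter obeying the weak gravity conjecture appears to remove this example [4]. Vacuum analogues have been proposed [5,6], but they rely on ergoregions, and in [6] the energy is probably unbounded below. All of this evidence is numerical or heuristic.

On the rigorous side, naked singularities have been constructed from special data [7]. Horizons have been excluded for certain five dimensional AdS data [8], and turbulent growth has been established for nonlinear waves on a fixed AdS black hole [9]. To our knowledge, no four dimensional counterexample in the sense of [2] has been proved.

We prove one here. The Maxwell field can be set to zero, so in units of the AdS length we solve $R_{ab}=-3g_{ab}$. The boundary metric is

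$$ds^2_\partial=-dt^2+a(t)^2dx^2+d\phi^2,\qquad H\equiv \dot a/a, \tag{1.1}$$

where $\phi$ has period $2\pi$ and $x$ may be periodic or not. We consider solutions invariant under translations and reflections of $x$ and $\phi$. The $\phi$ circle closes off smoothly on an axis in the bulk, as it does in the AdS soliton [10].

**Theorem.** *There is a smooth function $a(t)$, equal to $1$ for $t\le0$, with $|H|<3/5$ and $d^kH/dt^k\to0$ as $t\to\infty$ for every $k\ge1$, which has the following property. Let the initial data at $t=0$ be smooth, have the above symmetry, satisfy the corner conditions, and lie in a fixed neighbourhood of the AdS soliton. Then:*

1. *The solution with boundary metric (1.1) exists for all $t\geq 0$ and is smooth up to the conformal boundary.*
2. *Every point of the solution can send a light ray to the boundary.*
3. *On the axis, $\limsup_{t\to\infty}R_{abcd}R^{abcd}=\infty$.*

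The neighbourhood is a ball in a weighted $H^2$ norm defined in section III A.

The mechanism uses the AdS bubbles of nothing [11]. For constant $0<H<1/\sqrt3$ there are two of them, a large one and a small one, and they merge at $H=1/\sqrt3$. As $H\to0$, the large bubble becomes the soliton, while the curvature of the small bubble diverges. We steer the solution around the merger point, far along the small branch, and back. We then repeat this, going further each time.

There are two obstacles. First, small bubbles are expected to be unstable, so no adiabatic theorem is available. We instead prescribe the geometry of the axis and solve the equations outwards, reading off $a(t)$ at the end. Sideways evolution and motion along a path of steady states are both ideas from control theory [12,13].

Second, this gives only a single solution. To obtain an open set, we prove that a slowly expanding large bubble is nonlinearly stable. Waiting there between excursions brings all nearby solutions close enough together to survive the next one.

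Our boundary metric is specially designed, and we do not prove that the particular charged defect of [2] violates cosmic censorship. Section IV returns to these limitations. In section II we construct the reference solutions, and in section III we control their perturbations and prove the theorem.

## II. Solutions with an Expanding Boundary

We use the area element $r$ of the symmetry orbits as a coordinate, and write

$$ds^2=\frac{dr^2-c^2dt^2}{y}+e^{2\psi}dx^2+r^2e^{-2\psi}d\phi^2, \tag{2.1}$$

where $c,y,\psi$ depend on $t$ and $r\ge0$. With $\gamma=\psi-\frac12\ln r$, the field equations are

$$\psi_t=cp,\qquad (rp)_t=(rc\gamma_r)_r, \tag{2.2}$$

$$c_r=\frac{6rc}{y},\qquad \Big(\ln\frac cy\Big)_r=2r(\gamma_r^2+p^2)-\frac1{2r}. \tag{2.3}$$

The axis is at $r=0$, and the absence of a conical singularity requires $y=e^{2\psi}$ there.

The remaining Einstein equations follow from these. Indeed, (2.2) and (2.3) imply that $c\,(y_t/y+4rcp\gamma_r)$ is independent of $r$. It vanishes on the axis, so it vanishes everywhere, and this is the momentum constraint. The last equation then follows from the Bianchi identity.

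The boundary metric is (1.1) if, as $r\to\infty$,

$$e^{2\gamma}\to a,\qquad r^{-3/2}c\to 2a^{-1/2},\qquad y/4r^2\to1. \tag{2.4}$$

Rescaling $x$ gives the symmetry

$$(r,\,c,\,y,\,e^\psi,\,p,\,a)\to(\lambda r,\,\lambda c,\,\lambda^2y,\,\lambda e^\psi,\,p/\lambda,\,\lambda a). \tag{2.5}$$

The axis is totally geodesic, with metric $-d\tau^2+b(\tau)^2dx^2$, where $b=e^\psi$ and $d\tau=ce^{-\psi}dt$. Its Gauss curvature is $K=b''/b$. By symmetry and Einstein's equation, the normal plane also has curvature $K$, and the four mixed planes have curvature $-(3+K)/2$. Hence

$$R_{abcd}R^{abcd}\big|_{r=0}=24+12(1+K)^2. \tag{2.6}$$

The bubbles are

$$ds^2=\rho^2\big(-dt'^2+e^{2Ht'}dx^2\big)+\frac{d\rho^2}{F}+F\,d\phi^2,\qquad F=\rho^2+H^2-\frac M\rho . \tag{2.7}$$

Smoothness at the axis $\rho=\rho_0$ requires $F=0$ and $F'=2$ there. The solutions form a single family labelled by $h\ge0$:

$$\rho_0=\frac{2}{3+h^2},\qquad H=\frac{2h}{3+h^2},\qquad M=\rho_0^3(1+h^2). \tag{2.8}$$

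On the axis $b\propto e^{h\tau}$, so $K=h^2$. The soliton has $h=0$, the large bubbles have $h<\sqrt3$, and the small bubbles have $h>\sqrt3$.

Every bubble can be put in the form (2.1). Let $N=(F+3\rho^2+H^2)/2$, and set

$$r=e^{Ht'}\rho\sqrt F,\qquad t=t'-\int_\rho^\infty\frac{H\,d\rho}{\rho N}.$$

Then $dt$ is orthogonal to $dr$, and $y=e^{2Ht'}(N^2-H^2F)$ is positive because $N>H\sqrt F$. A translation of $t$ acts as the rescaling (2.5).

We now let $h$ vary slowly along the axis.

**Lemma 1.** *Given an integer $n\geq1$ and $\epsilon>0$, there are $D,k,\delta$ with the following property. Let $f(\tau)$ be smooth, and suppose that on each interval $|\tau-\tau_0|\le D$ its derivative $f'$ is within $\delta$ in $C^k$ of some constant $h_*\in[0,n]$.*

*Then there is a unique solution (2.1) with $b=e^f$, and it is smooth at the axis and at the conformal boundary. The slice through $\tau_0$ depends only on $f$ in that interval. At the boundary of this slice, $dt/d\tau$, $H$ and the first $n$ derivatives of $H$ are within $\epsilon$ of their values for the bubble $h_*$.*

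*Proof.* We use $\tau$ as the time coordinate and evolve in $r$. By translation and (2.5), take $\tau_0=f(\tau_0)=0$. For $r\le1$, with $S=\psi_r$, the equations are

$$\begin{aligned}
&S_r=\frac{p_\tau}{c}-\frac Sr+\frac{3(1-2rS)}{y},\qquad p_r=\frac{S_\tau}{c}-\frac{6rp}{y},\qquad \psi_r=S,\\
&(\ln y)_r=\frac{6r}{y}+2S-2r(S^2+p^2),\qquad (\ln c)_r=\frac{6r}y .
\end{aligned}\tag{2.9}$$

The data at $r=0$ are $S=0$, $p=f'e^{-f}$, $\psi=f$, $y=e^{2f}$ and $c=e^f$. The relation $\psi_\tau=cp$ is preserved.

For $r\ge1$, define

$$z=\frac2{\sqrt r},\quad u=r^{3/2}\gamma_r,\quad v=r^{3/2}p,\quad \hat c=r^{-3/2}c,\quad \theta=\sqrt r\Big(\frac{4r^2}y-1\Big).$$

The equations become

$$\begin{aligned}
&-u_z=\frac{v_\tau}{\hat c}-\frac{2u}z-\frac32\theta u,\qquad -v_z=\frac{u_\tau}{\hat c}-\frac32\theta v,\qquad -\gamma_z=u,\\
&-\theta_z=-\frac{2\theta}z-\frac32\theta^2+(2+z\theta)(u^2+v^2),\qquad -(\ln\hat c)_z=\frac32\theta ,
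\end{aligned}\tag{2.10}$$

and the metric is

$$z^2ds^2=(1+\tfrac12z\theta)(dz^2-\hat c^2d\tau^2)+4e^{2\gamma}dx^2+4e^{-2\gamma}d\phi^2 .$$

In particular, $a=e^{2\gamma}$ and $dt=\frac12\hat c\,e^\gamma d\tau$ at $z=0$.

Both systems are symmetric hyperbolic and are posed on finite intervals. The bubble solves them and is smooth up to the endpoints. Its radial light rays cross from the axis to infinity in finite $\tau$, and we take $D/2$ larger than this crossing time.

Cut off $f-h_*\tau$ so that it is unchanged for $|\tau|\le D/2$ and vanishes for $|\tau|\geq D$. Let $U$ be the difference between the resulting solution and the bubble. By finite propagation speed, $U$ is supported in a fixed compact set.

The only singular terms in the equations are $-S/r$, $-2u/z$ and $-2\theta/z$. They commute with $\partial_\tau$ and are dissipative in the direction of evolution, so they can be dropped from the usual energy inequality. Thus, while $\|U\|_{H^2(d\tau)}\le1$, each norm $\|U\|_{H^m(d\tau)}$ with $m\ge2$ grows at a bounded exponential rate in $r$ and in $-z$.

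We start the evolution at $r=\eta>0$ with the prescribed $U$, and let $\eta\to0$. For small $\delta$ this gives a solution reaching $z=0$, with $\|U\|_{H^m}$ bounded by a constant times its initial value. For large enough $k$, this is the claimed closeness at the boundary. The constants are uniform for $h_*\in[0,n]$. The same estimate for differences gives uniqueness and the domain of dependence, so the solutions for different $\tau_0$ fit together.

It remains to check smoothness at the endpoints, given that all $\tau$ derivatives are bounded.

At the axis, the first equation in (2.9) has the form $S=r^{-1}\int_0^r r'(\cdots)\,dr'$. It gains one $r$ derivative, as the other equations do, so all the variables are smooth in $r$. The symmetry $(r,S)\to(-r,-S)$ makes $S$ odd and the others even, and the metric is therefore smooth.

At infinity, $u$ and $\theta$ both obey equations of the form $(u/z^2)_z=-R/z^2$ with $R$ bounded. So $u$ and $\theta$ are $O(z)$, and then so are $v_z$ and $\hat c_z$. It follows that $R$ has no term linear in $z$, which is the only possible source of a logarithm. Repeated integration now gives smoothness at $z=0$. ∎

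## III. Results

### A. Perturbations

Fix a solution from Lemma 1, written in the boundary time $t$, and denote it by bars. Near the axis, $\bar c_r$ and $\bar\psi_r$ are $O(r)$. At large $r$,

$$\bar c\asymp r^{3/2},\quad (\ln\bar c)_r=\tfrac{3}{2r}+O(r^{-2}),\quad \bar\gamma_r=O(r^{-2}),\quad \bar p=O(r^{-3/2}),$$

and these expansions can be differentiated with $\partial_t$ and $r\partial_r$. Constants in this subsection are uniform on compact time intervals.

A second solution with the same $a(t)$ is described by $W=(w,q)=(\psi-\bar\psi,\,p-\bar p)$. Let $X$ be the space of such pairs with $w(\infty)=0$ and finite norm

$$\|W\|^2=\frac1a\int_0^\infty r\bar c\,(w_r^2+q^2)\,dr .$$

For a function $\sigma(r)$, define

$$A_\sigma W=\big(\sigma q,\ r^{-1}(r\sigma w_r)_r\big).$$

The wave operator $A_{\bar c}$ is skew-adjoint on $X$. Let $Y$ be its domain, with norm $\|W\|_Y=\|W\|+\|A_{\bar c}W\|$. This is the norm in the theorem. Both norms are invariant under (2.5).

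The Cauchy-Schwarz and Hardy inequalities give

$$\begin{aligned}
&|w|\lesssim\|W\|\,(1+|\ln r|)^{1/2}\quad(r\le1),\qquad |w|\lesssim\|W\|\,r^{-3/4}\quad(r\ge1),\\
&\int r(1+r)^{-1/2}w^2\,dr\lesssim\|W\|^2,\qquad |w_r|\lesssim(1+r)^{-9/4}\|W\|_Y .
\end{aligned}\tag{3.1}$$

In particular, the $Y$ norm controls $w$ uniformly up to the axis.

The constraints can be solved explicitly. Define

$$\ell(r)=\int_r^\infty2r'\big(\gamma_r^2+p^2-\bar\gamma_r^2-\bar p^2\big)dr',\qquad j=\ell-2w=\int_r^\infty2r'\big(\psi_r^2+p^2-\bar\psi_r^2-\bar p^2\big)dr',$$

and let $\Delta=c-\bar c$. Then (2.3), (2.4) and regularity on the axis are equivalent to

$$\Delta(0)=\bar c(0)\big(e^{-j(0)}-1\big),\qquad \Delta_r=\bar c_r\big(e^{-\ell}-1\big),\qquad y=\bar y\,e^{\ell}\,c/\bar c . \tag{3.2}$$

So $W$ is free data.

Both $j$ and $\ell$ are quadratic polynomials in $W$. For small $W$, Cauchy-Schwarz gives $|j|\lesssim\|W\|$ everywhere, and $|\ell|\lesssim r^{-5/4}\|W\|$ for $r\ge1$. Near the axis, the factor $\bar c_r=O(r)$ absorbs the logarithms from (3.1) in every term of the exponential series. Hence $\Delta$ is an analytic function of $W\in X$, depending smoothly on $t$, with values in the space $Z$ normed by

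$$\|\Delta\|_Z=|\Delta(0)|+\sup_r\ r^{-1/2}(1+r)^{5/4}|\Delta_r| .$$

The evolution equations (2.2) become

$$W_t=A_cW+B\Delta,\qquad B\Delta=\big(\bar p\,\Delta,\ r^{-1}(r\bar\gamma_r\Delta)_r\big). \tag{3.3}$$

At large $r$ we have $\Delta/\bar c=O(r^{-5/4})$ and $(\Delta/\bar c)_r=O(r^{-9/4})$. The two components of $B\Delta$ are $O(r^{-5/4})$ and $O(r^{-11/4})$ there, and the second is $O(r^{-1/2})$ at the axis. Together with (3.1), this gives

$$\|B\Delta\|\lesssim\|\Delta\|_Z,\qquad \|A_\Delta W\|\lesssim\|\Delta\|_Z\|W\|_Y . \tag{3.4}$$

For small $\|W\|$, the operator $A_c$ has the same domain $Y$, and it is skew-adjoint when the weight $\bar c$ is replaced by $c$. Moreover, (3.3) and (3.4) imply

$$\|W\|_Y\asymp\|W\|+\|W_t\|. \tag{3.5}$$

We call initial data *admissible* if all the time derivatives of $W$, computed from (3.3), lie in $Y$. This expresses smoothness and the corner conditions.

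**Lemma 2.** *Given a compact time interval and $\epsilon>0$, there is $\delta>0$ such that admissible data with $\|W\|_Y<\delta$ have a unique solution on that interval. It obeys $\|W\|_Y<\epsilon$ and is smooth at the axis and at the conformal boundary.*

*Proof.* Let $E_k=\int rc\,[(\partial_t^kw_r)^2+(\partial_t^kq)^2]\,dr$. Differentiating (3.3) $k$ times gives

$$\partial_t^{k+1}W=A_c\,\partial_t^kW+\sum_{i=1}^k\binom ki A_{\partial_t^ic}\,\partial_t^{k-i}W+\partial_t^k(B\Delta).$$

The first term drops out of $dE_k/dt$ by skew-adjointness. Since $\|\Delta_t\|_Z\lesssim\|W\|+\|W_t\|$, equations (3.4) and (3.5) give

$$\frac d{dt}(E_0+E_1)\lesssim(1+\|W\|_Y)(E_0+E_1).$$

For $k\ge2$, we use the equation to bound $\|\partial_t^iW\|_Y$ by $\|\partial_t^{i+1}W\|$ and lower order terms. The remaining terms are then at most linear in $E_k^{1/2}$, with coefficients controlled by $E_0,\dots,E_{k-1}$. So every $E_k$ stays finite while $\|W\|_Y$ is small.

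For local existence, we iterate (3.3) with $c$ and $\Delta$ taken from the previous step. Each linear problem is solvable by Kato's theorem [14], because its generators have a common domain, are $C^1$ in time, and are skew-adjoint for inner products that are $C^1$ in time. On a short interval, the estimate above bounds the iterates in $Y$, and (3.4) makes them contract in $X$. This also proves uniqueness. Gronwall's inequality extends the solution to the whole interval when $\delta$ is small.

Finally, (3.1) and (3.2) show that the variables in (2.9) and (2.10) have bounded time derivatives of all orders. The last part of the proof of Lemma 1 then gives smoothness. ∎

### B. Relaxation to the Large Bubble

**Lemma 3.** *Let the reference solution be a large bubble with $H>0$ sufficiently small. There are $\epsilon_0,C>0$ such that admissible data with $\|W(0)\|_Y\le\epsilon_0$ have a global solution, and*

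$$\|W(t)\|_Y\le Ce^{-Ht/4}\|W(0)\|_Y .$$

*Proof.* We first show that (3.3) is Hamiltonian. Work at $a=1$, let $g(\ell)=e^{-\ell}-1+\ell$, and define

$$G_0(W)=\frac12\int r\bar c\,(w_r^2+q^2)\,dr-\frac14\bar c(0)\,g(j(0))-\frac14\int\bar c_r\,g(\ell)\,dr .$$

The bounds on $j$ and $\ell$ show that $G_0$ is analytic on $X$ near zero. By (3.2), the variation of its last two terms is

$$\frac14\Delta(0)\,\delta j(0)+\frac14\int\Delta_r(\delta j+2\delta w)\,dr.$$

We integrate by parts, using $\delta j_r=-4r(\psi_r\delta w_r+p\,\delta q)$, and obtain

$$\delta G_0=\int\Big[r(cp-\bar c\bar p)\,\delta q+r(c\psi_r-\bar c\bar\psi_r)\,\delta w_r+\tfrac12\Delta_r\,\delta w\Big]dr .$$

So (3.3) reads $\omega(W_t,\cdot)=G_0'(W)$, where

$$\omega(W,\tilde W)=\int r(w\tilde q-q\tilde w)\,dr$$

is bounded on $X$ by (3.1).

Now use (2.5) to rescale every slice to $a=1$. The bubble becomes time independent, and (3.3) acquires the extra term $H(rw_r,(rq)_r)$. This term has norm $\lesssim H\|W\|_Y$, so (3.5) still holds for small $H$. The equation becomes

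$$\omega\big(W_t+\tfrac12HW,\ \cdot\ \big)=G'(W),\qquad G=G_0+H\int rq\,\big(rw_r+\tfrac12w\big)\,dr, \tag{3.6}$$

and the added quadratic form is bounded on $X$.

Next we show that $G''(0)$ is positive. At $H=0$, the reference solution is the soliton, for which $r^2=\rho^4-M\rho$ and $\bar c=2\rho^3-M/2$. With $c_0=\bar c(0)=3M/2$, one finds

$$\bar p=0,\qquad r\bar c\,\bar\gamma_r=-\frac{c_0}2,\qquad \frac{r\bar c_r}{\bar c}=\frac32-\frac{c_0}{\bar c}-\frac{c_0^2}{2\bar c^2}. \tag{3.7}$$

Let $I=\int_r^\infty \bar c_rw/\bar c^2\,dr'$. To linear order, $\ell=2c_0(w/\bar c-I)$ and $j(0)=-2c_0I(0)$. Since $(\bar cI^2)_r=\bar c_rI^2-2\bar c_rwI/\bar c$, we have

$$c_0\,j(0)^2+\int\bar c_r\ell^2\,dr=4c_0^2\int\frac{\bar c_rw^2}{\bar c^2}\,dr .$$

The last relation in (3.7) shows that $w_0=1+c_0/\bar c$ solves

$$(r\bar c\,w_{0,r})_r+c_0^2\,\bar c_r\,w_0/\bar c^2=0.$$

Therefore

$$G''(0)[W,W]=\int\Big[r\bar c\,(w_r^2+q^2)-\frac{c_0^2\bar c_rw^2}{\bar c^2}\Big]dr=\int r\bar c\,\Big[q^2+w_0^2\big((w/w_0)_r\big)^2\Big]dr .$$

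We have $1\le w_0\le2$ and $w_{0,r}=O(r^{-5/2})$, so Hardy's inequality gives

$$G''(0)[W,W]\gtrsim\|W\|^2. \tag{3.8}$$

The bubble depends smoothly on $H$ in the variables (2.9) and (2.10). Hence $G''(0)$ is continuous in $H$ in operator norm, and (3.8) persists for small $H$.

Finally, let $V=W_t$. Evaluate (3.6) on $W_t+\frac12HW$, and evaluate its time derivative on $V_t+\frac12HV$. The antisymmetry of $\omega$ gives

$$\frac{dG}{dt}=-\frac H2G'(W)[W],\qquad \frac d{dt}G''(W)[V,V]=-H\,G''(W)[V,V]+G'''(W)[V,V,V].$$

Set $\mathcal E=G(W)+G''(W)[V,V]$. For small $W$, equations (3.5) and (3.8) give $\mathcal E\asymp\|W\|_Y^2$. Also $G'(W)[W]=2G+O(\|W\|^3)$. So, for a constant $C_1$,

$$\dot{\mathcal E}\le-H\mathcal E+C_1\mathcal E^{3/2}.$$

For small data this implies $\mathcal E(t)\le e^{-Ht/2}\mathcal E(0)$. Lemma 2, applied repeatedly, gives global existence. ∎

The estimate (3.8) also shows that there are many admissible data near the soliton. By the Lax-Milgram lemma, the map $W\mapsto W_t$ from $Y$ to $X$ has an invertible derivative at zero, so it is a local diffeomorphism. Data for which $W_t$ is smooth and compactly supported are static near the boundary, and are therefore admissible. Such data are dense in a ball of $Y$.

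### C. Unbounded Curvature

We now prove the theorem. Fix $h_0\in(0,1)$ small enough for Lemma 3 to apply to the corresponding bubble, and call its expansion rate $H_0$. We build $f'(\tau)$ from a sequence of stages separated by waiting periods.

- In stage 1, $f'$ rises from $0$ to $h_0$.
- In stage $n\ge2$, $f'$ rises from $h_0$ to $n$, stays there for a proper time longer than 2, and returns to $h_0$.
- In each waiting period, $f'=h_0$.

We take stage $n$ slow enough for Lemma 1 to apply with $\epsilon=1/(50n)$. We also pad it with constant intervals, so that it begins and ends exactly on the soliton or the bubble $h_0$. Lemma 1 then produces a reference solution and a function $a(t)$. Since (2.8) gives $H\le1/\sqrt3$ for every bubble, this $a(t)$ has the properties in the theorem, whatever the lengths of the waiting periods.

Consider stage $n\ge2$, and let $\tau_n$ be the midpoint of its plateau. The reference solution satisfies

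$$\bar b(\tau_n+1)+\bar b(\tau_n-1)=2\cosh(n)\,\bar b(\tau_n).$$

By (3.1) and (3.2), both $b$ and the proper time along the axis depend continuously on $W\in Y$. Lemma 2 therefore gives $\delta_n>0$ such that any solution entering the stage with $\|W\|_Y<\delta_n$ has three properties. It exists throughout the stage, it leaves with $\|W\|_Y\le\epsilon_0$, and it obeys

$$b(\tau_n+1)+b(\tau_n-1)>2\cosh(n-1)\,b(\tau_n). \tag{3.9}$$

Here $\tau_n$ now denotes its own proper time on the same slice. Define $\delta_1$ in the same way, omitting (3.9).

If $b''\le(n-1)^2b$ held throughout $|\tau-\tau_n|\le1$, comparison with the hyperbolic cosine would give the reverse of (3.9). So $K>(n-1)^2$ somewhere in this interval, and (2.6) gives

$$R_{abcd}R^{abcd}>12(n-1)^4 \tag{3.10}$$

at that point.

The key fact is that $\delta_n$ does not depend on when stage $n$ begins. A change in the earlier waiting periods only translates the stage in time and rescales it by (2.5), and both operations preserve our norms. We can therefore choose the waiting periods last. After stage $n$, we wait for a time $T_n$ such that

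$$C\epsilon_0e^{-H_0T_n/4}<\delta_{n+1}.$$

Now take any admissible data with $\|W(0)\|_Y<\delta_1$. By induction, using Lemmas 2 and 3, the solution enters stage $n$ with $\|W\|_Y<\delta_n$ for every $n$. It is thus global and smooth, and it satisfies (3.10) in every stage. This proves parts 1 and 3.

For part 2, outgoing radial light rays obey $dr/dt=c$. During a waiting period, $s=r/a$ satisfies

$$\frac{ds}{dt}=\frac ca-H_0s\gtrsim(1+s)^{3/2},$$

because $H_0$ and $\epsilon_0$ are small. Every such ray therefore reaches infinity within a fixed time. We take each $T_n$ longer than this time. The outgoing ray from any point then escapes by the end of the next complete waiting period. ∎

If we ask for only one solution, the boundary can be made flat at late times.

**Corollary.** *There is a smooth vacuum solution, equal to the AdS soliton for $t\le0$ and with every point visible from the boundary, in which $H$ and all its derivatives tend to zero while $R_{abcd}R^{abcd}\to\infty$ on the axis.*

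*Proof.* Let $f'$ increase through the integers $0,1,2,\dots$, with each step slow enough for Lemma 1 to apply with $\epsilon\to0$. Make each plateau long enough for light to cross the corresponding bubble. Then $K=f''+f'^2\to\infty$, while (2.8) gives $H\to0$. ∎

## IV. Discussion

We have shown that a single smooth boundary metric drives an open set of initial data to unbounded visible curvature. In [2,3], both the continued growth of the curvature and its visibility were extrapolated from numerical solutions. Here they are proved, together with global existence. The example is also a vacuum one, so there is no electric field for charged matter to screen. Unlike the boundary metrics of [6], ours has no ergoregion.

The result has three limitations.

First, $a(t)$ is carefully tuned and is driven forever, although ever more slowly. We have proved stability under changes of the initial data, and we do not expect stability under uniformly small changes of $H$. The proposal of [2] uses a boundary condition that becomes static and needs no tuning. It remains open whether that proposal can be proved.

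Second, the open set lies within the polarised, toroidally symmetric vacuum solutions. The expansion of the $x$ direction should also damp other perturbations, including Maxwell fields, but we have not shown this. An extension of Lemmas 2 and 3 is all that would be needed, since the reference solution and the argument of section III C would be unchanged.

Third, as in [2,3], the curvature becomes unbounded only in infinite time. In the theorem it does so along a sequence of peaks. Our solutions contain no singularity at finite time, so they do not contradict the weaker statement that infinity remains complete.

## References

[1] R. Penrose, Riv. Nuovo Cim. **1** (1969) 252.

[2] G. T. Horowitz, J. E. Santos and B. Way, Class. Quant. Grav. **33** (2016) 195007, arXiv:1604.06465.

[3] T. Crisford and J. E. Santos, Phys. Rev. Lett. **118** (2017) 181101, arXiv:1702.05490.

[4] T. Crisford, G. T. Horowitz and J. E. Santos, arXiv:1709.07880; G. T. Horowitz and J. E. Santos, arXiv:1901.11096.

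[5] B. E. Niehoff, J. E. Santos and B. Way, arXiv:1510.00709.

[6] T. Crisford, G. T. Horowitz and J. E. Santos, arXiv:1805.06469.

[7] D. Christodoulou, Ann. Math. **140** (1994) 607; I. Rodnianski and Y. Shlapentokh-Rothman, Ann. Math. **198** (2023) 231; W. Zheng, arXiv:2609.33168.

[8] D. Dold, arXiv:1711.06700.

[9] C. Kehle and G. Moschidis, arXiv:2604.12118.

[10] G. T. Horowitz and R. C. Myers, Phys. Rev. D **59** (1999) 026005, hep-th/9808079.

[11] D. Birmingham and M. Rinaldi, hep-th/0205246; V. Balasubramanian and S. F. Ross, hep-th/0205290.

[12] M. Cirinà, SIAM J. Control **7** (1969) 198; T. Li and B.-Y. Zhang, J. Math. Anal. Appl. **225** (1998) 289.

[13] J.-M. Coron and E. Trélat, Commun. Contemp. Math. **8** (2006) 535.

[14] T. Kato, J. Fac. Sci. Univ. Tokyo Sect. I **17** (1970) 241.
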